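# Defects that split at every scale: the optimal size of singular sets without a monotonicity formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimizers of smooth uniformly convex integrals $\int F(Dv)$ in $\mathbb R^n$, and minimizing anisotropic harmonic maps, are regular outside a set of dimension less than $n-2$. The known examples reach dimension $n-3$. We show that every dimension $s\in(0,n-2)$ occurs in both problems, even with real-analytic data. We also prove that in dimension three, for analytic targets and sufficiently weak anisotropy, the singular set is locally finite.

## 1. Introduction

### Known results

Let $F:\mathbb R^{m\times n}\to\mathbb R$ be smooth, with

$$c\,\mathrm{Id}\le D^2F\le C\,\mathrm{Id}\qquad(0<c\le C). \tag{1}$$

Minimizers of $\int F(Dv)$ belong to $W^{2,p}_{\rm loc}$ for some $p>2$. They are smooth outside a closed set of Hausdorff dimension strictly less than $n-2$. This is due to Morrey, Giusti–Miranda, Giusti and Giaquinta–Giusti; see [Gi].

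Singular minimizers were constructed by Nečas [Ne] and, in dimension three, by Šverák–Yan [SY] and Mooney–Savin [MS]. These examples are homogeneous, and adding dummy variables gives singular sets of dimension at most $n-3$. Guerra and Tione [GT], who recently found a singular minimizer of a polyconvex integral in the plane, note that all earlier examples are homogeneous.

The same gap between $n-3$ and $n-2$ occurs in two related problems.

- **Anisotropic harmonic maps** minimize $\int W(Du)$ among maps into a closed manifold $N\subset\mathbb R^k$, where $W$ is a positive definite quadratic form. For $W=|Du|^2$, the monotonicity formula gives the Schoen–Uhlenbeck bound $n-3$. In general the best known bound is "strictly less than $n-2$"; see [HKL] and the references in [CL]. Contreras and Lamy [CL] write: "It is an open problem to find the optimal estimate on the dimension of the singular set for these anisotropic harmonic maps."
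- For **quadratic functionals** $\int A^{ij}_{ab}(u)\,\partial_iu^a\partial_ju^b$, Giaquinta and Giusti proved that the dimension is less than $n-2$ [GG1]. They obtained $n-3$ for bounded minimizers when the coefficients split as a product [GG2].

Fractal singular sets are known in other settings, such as non-autonomous integrands with non-standard growth [FMM] and stationary harmonic maps [JLY]. To my knowledge, no singular set of dimension greater than $n-3$ was known in any of the three problems above.

### New results

We close the gap in all three problems. Let $n\ge3$, let $0<s<n-2$, and let $B\subset\mathbb R^n$ be a ball.

**Theorem A.** *There are an integer $m$, a real-analytic $F:\mathbb R^{m\times n}\to\mathbb R$ satisfying (1), a Cantor set $K\subset B$ with $0<\mathcal H^s(K)<\infty$, and a Lipschitz map $v:\overline B\to\mathbb R^m$ such that:*

1. *$v$ is the unique minimizer of $\int_BF(Dv)$ in $v+H^1_0(B;\mathbb R^m)$;*
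2. *$v$ is real-analytic on $\overline B\setminus K$, and $Dv$ is discontinuous at every point of $K$;*
3. *for $p\ge1$, $v\in W^{2,p}(B)$ if and only if $p<n-s$.*

**Theorem B.** *The same set $K$ is exactly the singular set of:*

1. *a minimizer of $\int_BW(Du)$ in $H^1(B;N)$ with analytic boundary values, where $N\subset\mathbb R^k$ is a closed real-analytic manifold of dimension $2n-2$ and $W$ is a positive definite quadratic form on $\mathbb R^{k\times n}$ with constant coefficients;*
2. *a bounded minimizer of an unconstrained quadratic functional whose coefficients $A^{ij}_{ab}(u)$ are smooth, bounded and uniformly positive definite.*

In contrast, weak anisotropy cannot produce such sets in dimension three. Call $u\in H^1(O;N)$ a *$\delta$-minimizer* in an open set $O$ if

$$\int_{B'}|Du|^2\le(1+\delta)\int_{B'}|Dw|^2$$

for every ball $B'\Subset O$ and every $w\in H^1(B';N)$ with the same trace as $u$. This includes minimizers of any density satisfying $|P|^2\le W(x,u,P)\le(1+\delta)|P|^2$. A point is *singular* if $u$ is not continuous in any neighbourhood of it.

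**Theorem C.** *Let $N\subset\mathbb R^k$ be closed and real-analytic, and let $E_0>0$. There are $\delta>0$ and $C$ such that every $\delta$-minimizer $u:B_2\subset\mathbb R^3\to N$ with $\int_{B_2}|Du|^2\le E_0$ has at most $C$ singular points in $B_1$.*

For $N=\mathbb S^2$ and the Oseen–Frank energy with nearly equal constants, results of this kind go back to Almgren and Lieb [AL, §6.1]; see also [BL]. Their argument uses the classification of tangent maps into $\mathbb S^2$.

The integers $m$ and $k$ in Theorems A and B are not explicit. We make no claim about the Oseen–Frank energy with arbitrary constants.

### Method

The starting point for Theorem C is the analysis of Landau–de Gennes defects by Geng and Zarnescu [GZ], which builds on Millot–Pisante [MP]. They control a defect through the compact family of its blow-ups at all intermediate scales. Rescaling by the diameter of the core produces an entire minimizer, and an energy count shows that the core cannot split.

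Section 5 applies this scheme directly to prove Theorem C. For Theorems A and B we prescribe a compact family of blow-up geometries in which every core splits, and then construct the map and the energy.

The family comes from the Smale–Williams solenoid, as in Hirsch's foliation [Hi]. Minimality is certified by a quadratic null Lagrangian, an idea of Šverák and Yan [SY]. The main new step is to turn the search for both the map and the null Lagrangian into a *linear* inequality for a two-point kernel. We solve this inequality by transport along rays, which works when $s<n-2$.

We use four classical facts about real-analytic manifolds.

- **(F1)** Analytic sections of an analytic vector bundle over a closed analytic manifold are $C^2$-dense among smooth sections [Gr].
- **(F2)** A compact analytic submanifold of Euclidean space is the common zero set of finitely many global analytic functions whose differentials span its conormal space at each point [Ca].
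- **(F3)** A smooth function on Euclidean space can be approximated by an analytic one, together with its derivatives up to order two, within any prescribed positive continuous error [Wh].
- **(F4)** A closed analytic Riemannian manifold has an analytic isometric embedding in some Euclidean space [Na].

## 2. The space of blow-ups

Put $d=n-2$, $\mathbb T=\mathbb R^d/\mathbb Z^d$ and $\Pi=\{z\in\mathbb R^n:z_n=0\}$. The $d$-torus embeds analytically in $\mathbb R^{d+1}$ as an iterated hypersurface of revolution. Fix an analytic embedding $\gamma:\mathbb T\to\Pi\cap B_{1/2}$ and a constant $c_1>0$ with

$$|D\gamma|\le1,\qquad|\gamma(t)-\gamma(t')|\ge c_1\operatorname{dist}(t,t').$$

For a large integer $M$, set $\rho=M^{-d/s}$. Since $s<d$,

$$M^d\rho^s=1,\qquad M\rho\to0\quad\text{as }M\to\infty. \tag{2}$$

Write $\mathcal T_r=B_r\times\mathbb T$ and define

$$S(z,t)=(\gamma(t)+\rho z,\;Mt).$$

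Take $M$ so large that $8\rho<\min(1,c_1/M)$. Then $S(\overline{\mathcal T}_4)\subset\mathcal T_1$. The local diffeomorphism $S$ is injective on $\overline{\mathcal T}_4$, because $Mt=Mt'$ and $t\ne t'$ imply $|\gamma(t)-\gamma(t')|\ge c_1/M>8\rho$. Set

$$\Lambda=\bigcap_{j\ge0}S^j(\overline{\mathcal T}_4),\qquad\Omega=\mathcal T_4\setminus\Lambda,\qquad K=\{z:(z,0)\in\Lambda\}.$$

Since $S$ multiplies $z_n$ by $\rho$, we have

$$\Lambda\subset(\Pi\times\mathbb T)\cap S(\mathcal T_1). \tag{3}$$

Each slice $\{t=\text{const}\}$ of $S^j(\overline{\mathcal T}_4)$ consists of $M^{dj}$ disjoint balls of radius $4\rho^j$. Each of these contains $M^d$ balls of the next generation, all within the concentric ball of radius $\rho^j$. Thus $K$ is a Cantor set, and its pieces of generation $j$ are at least $6\rho^j$ apart. These coverings give $\mathcal H^s(K)<\infty$. Giving each piece mass $M^{-dj}=\rho^{sj}$, the mass distribution principle gives $\mathcal H^s(K)>0$.

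The map $S$ sends $\Omega$ injectively into itself, and its iterates eventually move any compact subset of $\Omega$ off any other. Hence

$$\Sigma=\Omega/(X\sim SX)$$

is an analytic manifold of dimension $2n-2$, and the projection $\pi:\Omega\to\Sigma$ is a local diffeomorphism. Every equivalence class meets the compact connected set

$$\mathcal D=\overline{\mathcal T}_2\setminus S(\mathcal T_2),$$

so $\Sigma$ is closed and connected. Give it any smooth Riemannian metric.

By a *quadratic null Lagrangian* we mean a linear combination $L$ of $2\times2$ minors. For $w\in H^1(B;\mathbb R^m)$, the integral $\int_BL(Dw)$ depends only on the trace of $w$, and $\operatorname{div}DL(Dw)=0$ weakly.

If $\Phi\circ S=\rho\Phi$ on $\Omega$, then $(D_z\Phi)\circ S=D_z\Phi$. So $D_z\Phi$ descends to $\Sigma$.

**Proposition 1.** *For large $M$ there are an integer $m$, a quadratic null Lagrangian $L$ on $\mathbb R^{m\times n}$, and an analytic map $\Phi:\Omega\to\mathbb R^m$ with $\Phi\circ S=\rho\Phi$, such that the map $U:\Sigma\to\mathbb R^{m\times n}$ defined by $U\circ\pi=D_z\Phi$ satisfies*

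$$L\big(U(P)-U(Q)\big)\ge c\operatorname{dist}(P,Q)^2\qquad(P,Q\in\Sigma) \tag{4}$$

*for some $c>0$.*

## 3. Proof of Proposition 1

We shall sum compactly supported functions over the fibres of $\pi$. Let $E\subset\Omega$ be compact. Since $\pi$ is a local diffeomorphism, $\Sigma$ is covered by finitely many open sets $V$ with the following property.

> **(Cov)** There are finitely many local inverses $\sigma_\alpha:V\to\Omega$ of $\pi$, with bounded derivatives of each order, whose images cover $E\cap\pi^{-1}(V)$ and lie at positive distance from one another.

Consequently, fibre sums of smooth functions supported in $E$ are smooth, and summation is continuous in every $C^r$ norm. The same holds on $E\times E$.

Write points of $\Omega$ as $X=(z,t)$ and tangent vectors as $\zeta=(h,\tau)\in\mathbb R^n\times\mathbb R^d$. For a function $H(X,\zeta)$ with compact support in $X$, define

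$$\overline H(P,\xi)=\sum_{\pi(X)=P}H\big(X,(d\pi_X)^{-1}\xi\big),\qquad\xi\in T_P\Sigma.$$

For $\omega\in\mathbb S^{n-1}$, put

$$\ell_\omega(h)=|h|^2-(h\cdot\omega)^2,\qquad q_\omega(\zeta)=\ell_\omega(h)+|\tau|^2,\qquad\mu(\zeta)=\min(1,|\zeta|^2).$$

### Step 1. Transport along rays

**Lemma 2.** *For large $M$ there is $f\in C_c^\infty(\Omega\times\mathbb S^{n-1})$ such that*

$$H_0(X,\zeta)=\int_{\mathbb S^{n-1}}\omega\cdot\nabla_zf(X,\omega)\,e^{-q_\omega(\zeta)}\,d\omega$$

*satisfies, for some $c>0$ and all $(P,\xi)\in T\Sigma$,*

$$\overline H_0(P,0)-\overline H_0(P,\xi)\ge c\min(1,|\xi|^2). \tag{5}$$

*Proof.* Call $(z,t,\omega)$ *free* if the ray $\{(z+\lambda\omega,t):\lambda\ge0\}$ misses $\Lambda$. This is an open condition. A *source* is a nonnegative function $a\in C_c^\infty(\Omega\times\mathbb S^{n-1})$ supported in the free set.

Fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $\overline B_2$. For a source $a$, extended by zero, put

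$$f_a(z,t,\omega)=\chi(z)\int_0^\infty a(z-\lambda\omega,t,\omega)\,d\lambda.$$

By freeness, $f_a\in C_c^\infty(\Omega\times\mathbb S^{n-1})$. Moreover,

$$\omega\cdot\nabla_zf_a=\chi a+b_a,\qquad b_a=(\omega\cdot\nabla\chi)\int_0^\infty a(z-\lambda\omega,t,\omega)\,d\lambda.$$

The error $b_a$ vanishes unless $z$ lies in the shell $\mathcal A=\{2\le|z|\le3\}$. Polar coordinates about $z$ give

$$\int|b_a(z,t,\omega)|\,d\omega\le\|\nabla\chi\|_\infty\int_{\mathbb R^n}\frac{\sup_\omega a(y,t,\omega)}{|z-y|^{n-1}}\,dy. \tag{6}$$

*The main source.* Let $\mathcal A'=B_4\setminus\overline B_1$. Choose a nonnegative $a_0\in C_c^\infty(\mathcal A'\times\mathbb S^{n-1})$, independent of $M$, such that:

- $a_0(y,\cdot)\not\equiv0$ for every $y\in\mathcal A$;
- if $(y,\omega)\in\operatorname{supp}a_0$, the ray $y+[0,\infty)\omega$ can meet $\Pi$ only inside $\mathcal A'$.

To construct it, take for each $y\in\mathcal A$ a direction $\pm e_n$ with $\pm y_n\ge0$. The ray condition holds in a neighbourhood of $(y,\pm e_n)$, so a finite sum of bump functions works.

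Define $a_1(S(y,t),\omega)=a_0(y,\omega)$ for $y\in\mathcal A'$, and $a_1=0$ elsewhere. A ray from the support of $a_1$ can meet $\Pi\times\mathbb T$ only in $S(\mathcal A'\times\mathbb T)$. This set is disjoint from $S(\mathcal T_1)$, so $a_1$ is a source by (3).

In each slice, $a_1$ is supported in $M^d$ balls of radius $4\rho$ inside $B_1$. Therefore (6) gives

$$\int|b_{a_1}|\,d\omega\le C_0M^d\rho^n, \tag{7}$$

with $C_0$ independent of $M$.

*The auxiliary source.* By (3), for every $X\in\mathcal D$ at least one of $(X,\pm e_n)$ is free. So there is a source $a_2$ with $a_2(X,\cdot)\not\equiv0$ for all $X\in\mathcal D$. Multiply it by a small positive constant so that it also satisfies (7). Set $f=f_{a_1}+f_{a_2}$.

*The balance.* For $\zeta\neq0$,

$$\tfrac12\,\mu(\zeta)\,q_\omega(\zeta/|\zeta|)\le1-e^{-q_\omega(\zeta)}\le\mu(\zeta).$$

Also $q_\omega(\zeta/|\zeta|)>0$ for all but at most two directions $\omega$. By compactness,

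$$\int a_0(y,\omega)\big(1-e^{-q_\omega(\zeta)}\big)\,d\omega\ge c_0\,\mu(\zeta)\qquad(y\in\mathcal A),$$

with $c_0>0$ independent of $M$. The same estimate holds for $a_2$ on $\mathcal D$, with some $c_2>0$ that may depend on $M$. Hence

$$H_0(X,0)-H_0(X,\zeta)\ge\Big(c_2\mathbf 1_{\mathcal D}+c_0\mathbf 1_{S(\mathcal A\times\mathbb T)}-2C_0M^d\rho^n\,\mathbf 1_{\mathcal A\times\mathbb T}\Big)(X)\;\mu(\zeta). \tag{8}$$

Sum (8) over all lifts $(X,\zeta)$ of $(P,\xi)$. If $(X,\zeta)$ is a lift, so is $(SX,\zeta')$, where

$$\zeta'=dS_X\zeta=(\rho h+D\gamma(t)\tau,\;M\tau).$$

We have $|\tau|\le|\zeta'|$ and $\rho|h|\le2|\zeta'|$, so $\mu(\zeta')\ge\rho^2\mu(\zeta)/9$. The negative term at $X\in\mathcal A\times\mathbb T$ is therefore absorbed by the $c_0$-term at $SX$, provided that $2C_0M^d\rho^n\le c_0\rho^2/9$. This condition reads

$$18\,C_0\,(M\rho)^{n-2}\le c_0,$$

and it holds for large $M$ by (2).

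Since $S$ is injective, different negative terms use different positive terms. Finally, $P$ has a lift in the compact set $\mathcal D$, and its $c_2$-term gives (5). ∎

From now on $M$ is fixed.

### Step 2. An antisymmetric potential

Let $\psi(r)=\int_0^1\lambda^{n-2}e^{-\lambda^2r}\,d\lambda$. Then

$$(n-1)\psi(r)+2r\psi'(r)=e^{-r},\qquad e^{-r}\le(n-1)\psi(r)\quad(r\ge0),$$

and $\psi(r)\to0$ as $r\to\infty$. Since $h\cdot\nabla\ell_\omega=2\ell_\omega$ and $\omega\cdot\nabla\ell_\omega=0$,

$$\sum_j\partial_{h_j}\big[(\omega_ih_j-\omega_jh_i)\,\psi(\ell_\omega(h))\big]=\omega_i\,e^{-\ell_\omega(h)}. \tag{9}$$

Let $\eta(\zeta)$ be a smooth cutoff equal to $1$ for $|\zeta|\le1$ and to $0$ for $|\zeta|\ge2$. For $R\ge1$ define

$$\kappa_{ij}(X,\zeta)=\eta(\zeta/R)\,e^{-|\tau|^2}\int f(X,\omega)\,(\omega_ih_j-\omega_jh_i)\,\psi(\ell_\omega(h))\,d\omega,$$

$$H=\sum_{i,j}\partial_{z_i}\partial_{h_j}\kappa_{ij}.$$

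The functions $\kappa_{ij}=-\kappa_{ji}$ are smooth and compactly supported. By (9), $H=H_0$ for $|\zeta|\le R$. Since $|h|\,|\nabla_\zeta(\eta(\zeta/R))|$ is bounded independently of $R$,

$$|H|+|H_0|\le Ce^{-|\tau|^2}\int\psi(\ell_\omega(h))\,d\omega$$

with $C$ independent of $R$. The right side tends to $0$ as $|\zeta|\to\infty$, by rotation invariance and dominated convergence.

Thus $|H-H_0|\le o(1)\,\mu(\zeta)$ uniformly as $R\to\infty$. By (5) and (Cov), we can fix $R$ so large that

$$\overline H(P,0)-\overline H(P,\xi)\ge c_3\min(1,|\xi|^2) \tag{10}$$

for some $c_3>0$. Since $\overline H$ has compact support, this also gives $\overline H(P,0)\ge c_3$.

### Step 3. From tangent vectors to pairs of points

For nearby points $X=(x,t)$ and $Y=(y,t')$ of $\mathbb R^n\times\mathbb T$, the midpoint and the difference are well defined. For small $\varepsilon>0$ set

$$k_{ij}(X,Y)=-\varepsilon\,\kappa_{ij}\Big(\frac{X+Y}2,\frac{X-Y}\varepsilon\Big),$$

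extended by zero. These functions are smooth and supported in $E\times E$, where $E\subset\Omega$ is a fixed compact neighbourhood of the $X$-support of $f$.

In the midpoint and difference variables,

$$\partial_{x_i}=\tfrac12\partial_{z_i}+\varepsilon^{-1}\partial_{h_i},\qquad\partial_{y_j}=\tfrac12\partial_{z_j}-\varepsilon^{-1}\partial_{h_j}.$$

Antisymmetry removes the terms with two $z$-derivatives or two $h$-derivatives. Hence

$$G(X,Y):=\sum_{i<j}(\partial_{x_i}\partial_{y_j}-\partial_{x_j}\partial_{y_i})\,k_{ij}=H\Big(\frac{X+Y}2,\frac{X-Y}\varepsilon\Big). \tag{11}$$

Define

$$\overline G(P,Q)=\sum_{\pi(X)=P,\ \pi(Y)=Q}G(X,Y).$$

For a function $g$ on $\Sigma\times\Sigma$, write

$$[g](P,Q)=g(P,P)+g(Q,Q)-g(P,Q)-g(Q,P).$$

**Lemma 3.** *For small $\varepsilon$ there is $c>0$ such that $[\overline G](P,Q)\ge c\operatorname{dist}(P,Q)^2$ on $\Sigma\times\Sigma$.*

*Proof.* The constants $C$, $C_1$ and those implicit in $O(\cdot)$ are independent of $\varepsilon$.

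By (Cov), $\overline G(P,P)=\overline H(P,0)\ge c_3$ for small $\varepsilon$. There is also $C_1\ge1$ such that $\overline G(P,Q)=0$ whenever $\operatorname{dist}(P,Q)\ge C_1\varepsilon$. For such pairs $[\overline G]\ge2c_3$, which suffices because $\Sigma$ is compact.

Otherwise write $P=\exp_Z(\xi/2)$ and $Q=\exp_Z(-\xi/2)$, with $|\xi|=\operatorname{dist}(P,Q)<C_1\varepsilon$. For small $\varepsilon$ this geodesic lies in one of the sets $V$ from (Cov), and

$$\overline G(P,Q)=\sum_\alpha G(\sigma_\alpha P,\sigma_\alpha Q).$$

Taylor expansion along the geodesic gives

$$\tfrac12(\sigma_\alpha P+\sigma_\alpha Q)=\sigma_\alpha Z+O(|\xi|^2),\qquad\sigma_\alpha P-\sigma_\alpha Q=(d\sigma_\alpha)_Z\,\xi+O(|\xi|^3).$$

Since $H$ is Lipschitz and $|\xi|^3/\varepsilon\le C_1|\xi|^2$, we obtain

$$\overline G(P,Q)=\overline H(Z,\xi/\varepsilon)+O(|\xi|^2),\qquad\overline G(Q,P)=\overline H(Z,-\xi/\varepsilon)+O(|\xi|^2).$$

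Since $\overline H(\cdot,0)$ is smooth,

$$\overline G(P,P)+\overline G(Q,Q)=2\overline H(Z,0)+O(|\xi|^2).$$

By (10),

$$[\overline G](P,Q)\ge2c_3\min(1,|\xi|^2/\varepsilon^2)-C|\xi|^2\ge\Big(\frac{2c_3}{C_1^2\varepsilon^2}-C\Big)|\xi|^2.$$

The last coefficient is positive for small $\varepsilon$. ∎

### Step 4. Finitely many components

Fix such an $\varepsilon$. Integrating the mixed second derivative of $g$ along a minimizing geodesic in each variable gives

$$|[g](P,Q)|\le C\|g\|_{C^2}\operatorname{dist}(P,Q)^2.$$

So the conclusion of Lemma 3 survives small $C^2$ perturbations of $\overline G$.

Each $k_{ij}$ is a $C^4$ limit of finite sums of products $\phi(X)\tilde\phi(Y)$, with smooth factors supported in a fixed compact subset of $\Omega$. To see this, expand in a Fourier series on a large torus and multiply by cutoffs in $X$ and in $Y$.

Inserting a sufficiently good approximation in (11), we obtain $\phi_1,\dots,\phi_m\in C_c^\infty(\Omega)$, with $m$ even, and indices $i_l<j_l$, such that

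$$G'(X,Y)=\sum_{l=1}^{m/2}\big(\partial_{i_l}\phi_{2l-1}(X)\,\partial_{j_l}\phi_{2l}(Y)-\partial_{j_l}\phi_{2l-1}(X)\,\partial_{i_l}\phi_{2l}(Y)\big)$$

satisfies $[\overline{G'}]\ge c\operatorname{dist}^2$ for some $c>0$. Here $\partial_i=\partial_{z_i}$. Define

$$L(A)=\sum_{l=1}^{m/2}\big(A^{2l-1}_{i_l}A^{2l}_{j_l}-A^{2l-1}_{j_l}A^{2l}_{i_l}\big),\qquad\Phi^a(X)=\sum_j\rho^{-j}\phi_a(S^jX).$$

The last sum runs over all $j\ge0$ and those $j<0$ for which $X\in S^{|j|}(\Omega)$. It is locally finite, and each term extends smoothly by zero. So $\Phi$ is smooth, and $\Phi\circ S=\rho\Phi$.

Since $S^j$ dilates the $z$ variable by $\rho^j$,

$$U^a_i(P)=\sum_{\pi(X)=P}\partial_i\phi_a(X).$$

Expanding the quadratic form gives $L(U(P)-U(Q))=[\overline{G'}](P,Q)$. This proves (4).

Finally, maps satisfying $\Phi\circ S=\rho\Phi$ are the sections of the analytic vector bundle

$$(\Omega\times\mathbb R^m)/\big((X,y)\sim(SX,\rho y)\big)$$

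over $\Sigma$. By (F1), we may replace $\Phi$ by a $C^2$-close analytic section. This changes $U$ by a map with arbitrarily small Lipschitz constant, so (4) persists. Proposition 1 is proved. ∎

## 4. Proofs of Theorems A and B

By (4), $|U(P)-U(Q)|\ge c'\operatorname{dist}(P,Q)$ for some $c'>0$. So $U$ is an embedding, and $\Gamma=U(\Sigma)$ is a closed analytic submanifold of $\mathbb R^{m\times n}$. Since $U$ is Lipschitz, there is $\nu>0$ such that $L_0=L-\nu|\cdot|^2$ satisfies

$$L_0(A-A')\ge\nu|A-A'|^2\qquad(A,A'\in\Gamma). \tag{12}$$

In particular, $L_0\ge\nu|\cdot|^2$ on every tangent space of $\Gamma$.

### The map

By scaling, we may take $B=B_2$. Define $v(z)=\Phi(z,0)$ on $B_4\setminus K$ and $v=0$ on $K$.

We have $|\Phi|\le C\rho^j$ on $S^j(\mathcal D)$, so $v$ is continuous. Off $K$ it is analytic, with $Dv\in\Gamma$. Since $\mathcal H^{n-1}(K)=0$, almost every line in each coordinate direction misses $K$. Hence $v$ is Lipschitz.

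Let $x\in K$. For each $j$ there are $t_j\in\mathbb T$ and $z_j$ with $|x-z_j|<2\rho^j$ and $S^j(y,t_j)=(z_j+\rho^jy,0)$. Thus

$$Dv(z_j+\rho^jy)=U(\pi(y,t_j))\qquad(|y|=2).$$

Because $U\circ\pi$ is an immersion, its oscillation on $\partial B_2\times\{t\}$ is positive, uniformly in $t\in\mathbb T$. So $Dv$ has no limit at $x$. This proves Theorem A(2).

Up to a null set, $B\setminus K$ is the disjoint union over $j\ge0$ of $M^{dj}$ slices of $\mathcal D$, each translated and scaled by $\rho^j$. On these pieces $|D^2v|$ is comparable to $\rho^{-j}$, again because $U\circ\pi$ is an immersion. Therefore

$$\int_{B\setminus K}|D^2v|^p\asymp\sum_jM^{dj}\rho^{(n-p)j}=\sum_j\rho^{(n-s-p)j}.$$

The sum is finite exactly when $p<n-s$. In that case the pointwise second derivatives are weak derivatives, since almost every coordinate line misses $K$. This proves Theorem A(3). In particular, $v\in W^{2,2}(B)$.

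### The convex integrand

We adapt the extension argument of [SY, MS]. Let $e$ be the sum of the squares of the functions given by (F2) for $\Gamma$. Then $e$ is analytic and positive off $\Gamma$. It vanishes on $\Gamma$ together with its gradient, and $e\ge c\operatorname{dist}(\cdot,\Gamma)^2$ near $\Gamma$.

Put $g=L_0+\beta e$, with $\beta$ large. Let $A'\in\Gamma$, let $A$ be near $\Gamma$, and let $A''$ be the point of $\Gamma$ nearest to $A$. By (12) and Young's inequality,

$$\begin{aligned}g(A)-g(A')-Dg(A')\cdot(A-A')&=L_0(A-A')+\beta e(A)\\&\ge\tfrac\nu2|A''-A'|^2+(c\beta-C)|A-A''|^2\\&\ge\tfrac\nu4|A-A'|^2.\end{aligned}\tag{13}$$

Hence $D^2g$ is positive definite on $\Gamma$, and therefore near $\Gamma$.

On a sufficiently thin compact neighbourhood $\mathcal U$ of $\Gamma$, the function $g$ lies above each of its tangent planes at points of $\mathcal U$. For pairs of points closer than a fixed small distance, this follows from the Hessian bound. For the remaining pairs, it follows from (13) by continuity.

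The supremum of these tangent planes is a convex Lipschitz function on $\mathbb R^{m\times n}$ that equals $g$ on $\mathcal U$. Let $g_\sigma$ be its mollification at scale $\sigma$, which is convex and has bounded Hessian. Take $\vartheta\in C_c^\infty(\operatorname{int}\mathcal U)$ equal to $1$ near $\Gamma$, and set

$$F_0=g_\sigma+\vartheta\,(g-g_\sigma)+\nu|\cdot|^2.$$

The middle term tends to $0$ in $C^2$ as $\sigma\to0$. For a fixed small $\sigma$, we therefore have $\nu\,\mathrm{Id}\le D^2F_0\le C\,\mathrm{Id}$. Also $F_0=L+\beta e$ near $\Gamma$.

The function $w_0=(F_0-L)/e$ equals $\beta$ near $\Gamma$, so it extends smoothly to the whole space. By (F3), choose an analytic $w$ with $|D^2(e(w-w_0))|\le\nu/2$ everywhere. Then

$$F=L+ew$$

is analytic, satisfies (1), and has $DF=DL$ on $\Gamma$.

Since $Dv\in\Gamma$ almost everywhere, $\operatorname{div}DF(Dv)=\operatorname{div}DL(Dv)=0$. Thus, for every $\varphi\in H^1_0(B;\mathbb R^m)$,

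$$\int_BF(Dv+D\varphi)\ge\int_BF(Dv)+\frac\nu4\int_B|D\varphi|^2.$$

This completes the proof of Theorem A. ∎

### Anisotropic harmonic maps

For a tensor $T=(T^a_{ij})$, let $T_j$ be the matrix $(T^a_{ij})_{a,i}$, and put

$$(T^*)^a_{ij}=T^a_{ji},\qquad\mathcal L(T)=\sum_jL(T_j).$$

For a map $p:B\to\mathbb R^{m\times n}$ with columns $p_1,\dots,p_n$, write $(Dp)^a_{ij}=\partial_jp^a_i$. Then

$$\mathcal L(Dp)=\sum_jL(\partial_jp),\qquad\mathcal L((Dp)^*)=\sum_jL(Dp_j).$$

Since $|\mathcal L(T^*)-\mathcal L(T)|\le C|T||T-T^*|$, the quadratic form

$$W_1(T)=\mathcal L(T^*)-\mathcal L(T)+\nu|T|^2+\beta_1|T-T^*|^2$$

is positive definite for large $\beta_1$. By construction,

$$W_1(Dp)+\sum_jL_0(\partial_jp)=\sum_jL(Dp_j)+\beta_1|Dp-(Dp)^*|^2. \tag{14}$$

The integral of the first term on the right depends only on the trace of $p$. The second term is nonnegative and vanishes for $p=Dv$, which lies in $H^1(B)$. Hence **$p=Dv$ minimizes the integral of (14) among all $H^1$ maps with its trace.**

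*Proof of Theorem B(1).* By (12), $L_0$ restricts to an analytic Riemannian metric on $\Gamma$. Let $J:\Gamma\to\mathbb R^q$ be an analytic isometric embedding for this metric, given by (F4). Set

$$N=\{(A,J(A)):A\in\Gamma\}\subset\mathbb R^{mn+q},\qquad W(T,T')=W_1(T)+|T'|^2.$$

The form $W$ is positive definite and has constant coefficients.

Every map in $H^1(B;N)$ has the form $(p,J\circ p)$ with $p\in H^1(B;\Gamma)$, and

$$|D(J\circ p)|^2=\sum_jL_0(\partial_jp)\quad\text{a.e.}$$

Its energy density is therefore exactly (14). So $u=(Dv,J\circ Dv)$ is a minimizer. It is analytic on $\overline B\setminus K$ and discontinuous at every point of $K$. ∎

*Proof of Theorem B(2).* For $A$ in a tubular neighbourhood of $\Gamma$, let $P_A^\perp$ be the projection onto the normal space at the nearest point of $\Gamma$. Take a cutoff $0\le\vartheta\le1$, compactly supported in that neighbourhood and equal to $1$ on $\Gamma$. Put

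$$Q_A(\xi)=\vartheta(A)|P_A^\perp\xi|^2+(1-\vartheta(A))|\xi|^2.$$

By (12), $L_0+\beta_2Q_A\ge0$ for all $A$ if $\beta_2$ is large. Thus

$$W_1(Dp)+\sum_j(L_0+\beta_2Q_p)(\partial_jp)$$

is a quadratic density with smooth, bounded, uniformly positive definite coefficients. It is at least (14), with equality for $p=Dv$. So $Dv$ is a minimizer. ∎

## 5. Proof of Theorem C

Here $n=3$. Write $\theta_u(x,r)=r^{-1}\int_{B_r(x)}|Du|^2$. A *cone* is a nonconstant $0$-homogeneous minimizing harmonic map $\mathbb R^3\to N$. Its *density* is the constant value of $\theta(0,r)$. We need three standard facts.

**(a) Small energy.** *There are $\varepsilon_0,\delta_0>0$, depending only on $N$, such that a $\delta_0$-minimizer with $\theta_u(x,r)\le\varepsilon_0$ is continuous near $x$.*

We recall the argument, since $u$ need not satisfy an equation. Scale to $B_1$ and put $\theta=\theta_u(0,1)$. Choose $r'\in(\frac12,1)$ with $\int_{\partial B_{r'}}|Du|^2\le2\theta$, and let $h$ be the harmonic extension of $u|_{\partial B_{r'}}$.

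On a two-dimensional sphere $H^1$ embeds in BMO, so the Poisson formula gives $\operatorname{dist}(h,N)\le C\sqrt\theta$. For small $\theta$, comparison with the projection of $h$ onto $N$ yields

$$\int_{B_{r'}}|D(u-h)|^2=\int_{B_{r'}}\big(|Du|^2-|Dh|^2\big)\le C(\delta_0+\sqrt\theta)\,\theta.$$

Interior estimates for $h$ then give, for $\lambda\le\frac14$,

$$\theta_u(0,\lambda)\le C\big(\lambda^2+\lambda^{-1}(\delta_0+\sqrt\theta)\big)\theta.$$

This is at most $\theta/2$ if first $\lambda$, and then $\delta_0$ and $\theta$, are small. Iteration at nearby centres and Morrey's lemma prove (a).

**(b) Compactness.** *If $\delta_j\to0$, a sequence of $\delta_j$-minimizers with locally bounded energy has a subsequence converging strongly in $H^1_{\rm loc}$ to a minimizing harmonic map.*

This is Luckhaus' compactness argument [Lu], [Si, §2.9]. Minimality enters that argument through one energy comparison, in which the extra factor $1+\delta_j$ tends to $1$. By (a) and strong convergence, limits of singular points are singular points of the limit.

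**(c) Cones** (see [Si, Chapters 2–3]). For a minimizing harmonic map $w$, the function $\theta_w(x,\cdot)$ is nondecreasing, and it is constant only if $w$ is homogeneous about $x$. Tangent maps at singular points are cones. So are blow-downs of nonconstant entire minimizers with bounded $\theta_w(0,\cdot)$. Cones are smooth away from the origin.

Cones of bounded density form a compact set in $C^\infty(\mathbb S^2;N)$. For analytic $N$, the Łojasiewicz–Simon inequality implies that a harmonic map $\mathbb S^2\to N$ sufficiently $C^3$-close to a given one has the same energy. Hence *only finitely many densities lie below any given bound*.

### Crowded cones

Call a cone *crowded* if it is the $H^1_{\rm loc}(B_3)$ limit of $\delta_j$-minimizers $u_j$ with $\delta_j\to0$ and $\#(\operatorname{Sing}u_j\cap B_1)\to\infty$. Infinite cardinalities are allowed.

Suppose $u_j\to w$ as in (b), and the number of singular points of $u_j$ in a fixed compact set tends to infinity. By compactness, that set contains a point $y$ such that

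$$\limsup_j\#\big(\operatorname{Sing}u_j\cap B_r(y)\big)=\infty\quad\text{for every }r>0.$$

A diagonal argument then shows that

$$y\in\operatorname{Sing}w,\ \text{ and every tangent map of }w\text{ at }y\text{ is crowded.} \tag{15}$$

If Theorem C fails, (b) and (15) produce a crowded cone. By (c), we can choose one of least density $\Theta$. Let $u_j$ be a corresponding sequence. Choose $\eta\in(0,\Theta)$ so that $\Theta$ is the only density in $[\Theta-\eta,\Theta+\eta]$.

### Rescaling at the core

The singular points of $u_j$ in $\overline B_2$ tend to the origin. After translations tending to zero, we may assume that $0\in\operatorname{Sing}u_j$. The core radius

$$d_j=\max\{|x|:x\in\operatorname{Sing}u_j\cap\overline B_1\}$$

is positive for large $j$ and tends to $0$.

Let $r_j$ be the least $r\ge d_j$ such that $|\theta_{u_j}(0,\cdot)-\Theta|\le\eta$ on $[r,1]$. Since $\theta_{u_j}(0,\cdot)\to\Theta$ locally uniformly on $(0,1]$, this is well defined for large $j$, and $r_j\to0$. By continuity,

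$$r_j=d_j\qquad\text{or}\qquad|\theta_{u_j}(0,r_j)-\Theta|=\eta. \tag{16}$$

Pass to a subsequence along which one of these alternatives always holds.

The maps $u_j(r_j\,\cdot)$ have locally bounded energy. By (b), a subsequence converges to an entire minimizer $w$, with $0\in\operatorname{Sing}w$ and $|\theta_w(0,R)-\Theta|\le\eta$ for all $R\ge1$. The limit of $\theta_w(0,R)$ as $R\to\infty$ is the density of a cone, so it equals $\Theta$. This limit does not depend on the centre.

The number of singular points of $u_j(r_j\,\cdot)$ in $\overline B_1$ tends to infinity. By (15), $w$ has a crowded tangent map at some $y\in\overline B_1$. Its density is at least $\Theta$, by the choice of $\Theta$. Monotonicity now forces $\theta_w(y,\cdot)\equiv\Theta$, so $w$ is a cone with vertex $y$. Since $0$ is singular, $y=0$.

Thus $w$ has no singular point on $\partial B_1$, and $\theta_w(0,1)=\Theta$. The first statement contradicts the first alternative in (16), and the second contradicts the second. ∎
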